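\documentclass[11pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\def\Xint#1{\mathchoice
{\XXint\displaystyle\textstyle{#1}}%
{\XXint\textstyle\scriptstyle{#1}}%
{\XXint\scriptstyle\scriptscriptstyle{#1}}%
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}%
\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}
\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\avgint{\Xint-}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Aav}{\mathcal A^{\mathrm{av}}}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
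\newcommand{\Ss}{\mathcal S}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Operator weights]{Singular integrals, factorization and extrapolation for operator weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we extend the theory of matrix $\A_p$ weights to infinite dimensions. For an operator weight $W$ of bounded mean oscillation on a UMD space, we show that the Hilbert transform is bounded on $L^p(W)$ exactly when $W$ satisfies the $\A_p$ condition of Nazarov, Treil and Volberg. Under Roudenko's condition we bound every Calder\'on--Zygmund operator, and we prove the Jones factorization and Rubio de Francia extrapolation theorems, all with constants independent of the dimension. For singular integrals we find the sharp power of the characteristic for every $1<p<\infty$. It is larger than in any fixed dimension: when $p=2$, the exponent $3/2$ is replaced by $2$.
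\end{abstract}

\maketitle

\section{Introduction}

Our goal is to carry the theory of matrix $\A_p$ weights over to weights whose values are operators on an infinite dimensional space. We prove weighted norm inequalities for singular integrals, with the best possible exponent, together with factorization and extrapolation theorems. Our starting point is the work of Bownik and Cruz-Uribe~\cite{BC}, whose normalization we follow. We begin with some background.

Let $\|h\|_{p,Q}=(\avgint_Q|h|^p)^{1/p}$. A scalar weight $w$ belongs to $\A_p$, $1<p<\infty$, if
\[ [w]_{\A_p}=\sup_Q\|w\|_{p,Q}\|w^{-1}\|_{p',Q}<\infty, \]
where $Q$ runs over all cubes in $\R^n$ with sides parallel to the axes. Thus $[w]_{\A_p}^p$ is the classical $A_p$ characteristic of $w^p$. The scalar theory rests on three results. First, $\A_p$ characterizes the inequality $\|wHf\|_p\le C\|wf\|_p$ for the Hilbert transform $H$, and implies it for every Calder\'on--Zygmund operator~\cite{HMW,CF}; the sharp constant was found by Hyt\"onen~\cite{Hy}. Second, every $\A_p$ weight factors into endpoint weights~\cite{J}. Third, a weighted inequality for one value of $p$ extrapolates to all the others~\cite{RdF}.

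\medskip

For a $d\times d$ matrix weight $W$, let $\|f\|_{L^p(W)}=\||Wf|\|_p$. Here the $\A_p$ condition has two forms. The original one, due to Nazarov, Treil and Volberg~\cite{TV,NT,V}, says that the averaging operators $A_Qf=\chi_Q\avgint_Qf$ are uniformly bounded:
\begin{equation}\label{eqn:av}
[W]_{\Aav_p}=\sup_Q\|A_Q\|_{L^p(W)}<\infty.
\end{equation}
The second, due to Roudenko~\cite{R}, is the definition adopted in~\cite{BC}. Write
\[ D(x,y)=D_W(x,y)=|W(x)W^{-1}(y)|_{\op}. \]
Then $W\in\A_p$ if
\begin{equation}\label{eqn:Ap}
[W]_{\A_p}=\sup_Q\bigg(\avgint_Q\bigg(\avgint_QD(x,y)^{p'}\,dy\bigg)^{\frac p{p'}}dx\bigg)^{\frac1p}<\infty.
\end{equation}
The two quantities are comparable, with constants that depend on $d$.

All three scalar results are now known for matrix weights. The Hilbert transform was treated in~\cite{TV,NT,V}, and general singular integrals by Christ and Goldberg~\cite{CG,G}. Factorization and extrapolation were proved in~\cite{BC}. Moreover, every Calder\'on--Zygmund operator satisfies
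\begin{equation}\label{eqn:fixed-d}
\|T\|_{L^p(W)}\le C(n,d,p,T)[W]_{\A_p}^{pp'-1}.
\end{equation}
This is due to Nazarov, Petermichl, Treil and Volberg~\cite{NPTV} when $p=2$, and to Cruz-Uribe, Isralowitz and Moen~\cite{CIM} in general. The exponent was shown to be sharp for $p=2$ by Domelevo, Petermichl, Treil and Volberg~\cite{DPTV}, and very recently for all $p$ by Jiao, Quan, Wu and Xie~\cite{JQWX}; see also Bu, Yang and Yuan~\cite{BYY}.

The constants in these theorems depend on $d$, since their proofs replace a norm by its John ellipsoid or sum over a basis. In infinite dimensions the best known results are negative. Gillespie, Pott, Treil and Volberg~\cite{GPTV1,GPTV2} showed that \eqref{eqn:av} controls neither martingale transforms nor the Hilbert transform on $L^2(W)$. Hyt\"onen, Li, Yang and Yuan~\cite{HLYY} have extended such counterexamples to all $p$ and all infinite dimensional Banach spaces; their theory of operator-weighted function spaces is built without $L^p$ estimates for singular integrals. The closest positive result that we know of is due to Pott~\cite{P}. She proved that $H$ is bounded on $L^2(W)$, for $W$ acting on a Hilbert space, if $W$ and $W^{-1}$ satisfy a reverse H\"older inequality in the operator norm.

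\medskip

We can now describe our results. Let $X$ be a separable reflexive Banach space. An \emph{operator weight} is a function $W$ on $\R^n$ whose values are bounded invertible operators on $X$, such that $W(\cdot)v$ and $W^{-1}(\cdot)v$ are measurable for each $v\in X$. The norm of a linear operator on $L^p(W)$ is computed on $L^\infty_c(\R^n,X)$; the functions in this class with finite norm are dense in $L^p(W)$. Definitions \eqref{eqn:av} and \eqref{eqn:Ap} still make sense, but they are no longer equivalent. We say that $W$ has \emph{bounded mean oscillation} if
\[ \|W\|_{\BMO}=\sup_Q\avgint_Q\avgint_Q\log^+D(x,y)\,dx\,dy<\infty. \]
For a scalar weight this says that $\log w$ is in $\BMO$. In finite dimensions it follows from \eqref{eqn:av}. Our first theorem shows that this is the only consequence of finite dimensionality that the theorem of Nazarov, Treil and Volberg needs. (Smooth Calder\'on--Zygmund operators are defined in Section~\ref{section:maximal}; they include the Hilbert, Riesz and Beurling transforms.)

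\begin{theorem}\label{thm:bmo}
Fix $1<p<\infty$. Let $X$ be a separable UMD space and let $W$ be an operator weight of bounded mean oscillation. If $W\in\Aav_p$, then every smooth Calder\'on--Zygmund operator $T$ satisfies
\[ \|T\|_{L^p(W)}\le C(n,p,T,X)\,e^{C(n)\|W\|_{\BMO}}[W]_{\Aav_p}^{pp'}. \]
When $n=1$ we also have $[W]_{\Aav_p}\le\pi\|H\|_{L^p(W)}$. Hence, the Hilbert transform is bounded on $L^p(W)$ if and only if $W\in\Aav_p$.
\end{theorem}

Under Roudenko's condition we need neither smoothness nor a separate hypothesis on the oscillation.

\begin{theorem}\label{thm:Ap}
Fix $1<p<\infty$ and let $X$ be a separable UMD space. For every operator weight $W\in\A_p$ and every Calder\'on--Zygmund operator $T$,
\[ \|T\|_{L^p(W)}\le C(n,p,T,X)[W]_{\A_p}^{pp'}. \]
\end{theorem}

In both theorems the constant depends on $X$ only through the norm of $T$ on $L^s(\R^n,X)$, where $s=\min\{p,p'\}$. It is therefore the same for all Hilbert spaces, and in particular for matrix weights of all sizes. The exponent is one more than that in~\eqref{eqn:fixed-d}, and this increase cannot be avoided.

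\begin{theorem}\label{thm:sharp}
Fix $1<p<\infty$. For every integer $N\ge4$ there exist $d$ and a real $d\times d$ matrix weight $W$ on $\R$ such that
\[ [W]_{\Aav_p}\le[W]_{\A_p}\le C(p)N,\qquad\|W\|_{\BMO}\le C(p),\qquad\|H\|_{L^p(W)}\ge c(p)N^{pp'}. \]
Thus the exponent $pp'$ is sharp in Theorems~\ref{thm:bmo} and~\ref{thm:Ap}.
\end{theorem}

\begin{remark}
In the traditional normalization $[\,\cdot\,]_{A_p}=[\,\cdot\,]_{\A_p}^p$. For $p=2$ the sharp exponent is therefore $1$ for scalar weights, $3/2$ for matrix weights of a fixed size $d\ge2$, and $2$ for operator weights.
\end{remark}

The two main theorems of~\cite{BC} also hold in infinite dimensions. As in that paper, define the endpoint classes by
\[ [W]_{\A_1}=\sup_Q\esssup_{y\in Q}\avgint_QD(x,y)\,dx,\qquad
[W]_{\A_\infty}=\sup_Q\esssup_{x\in Q}\avgint_QD(x,y)\,dy. \]

\begin{theorem}\label{thm:factorization}
Fix $1<p<\infty$. An operator weight $W$ is in $\A_p$ if and only if there exist positive scalar functions $u_0,\,u_1$ with $u_0^{1/p}u_1^{1/p'}=1$ such that $W_0=u_0W\in\A_1$ and $W_1=u_1W\in\A_\infty$. In this case $[W]_{\A_p}\le[W_0]_{\A_1}^{2/p}[W_1]_{\A_\infty}^{1/p'}$, and the factors can be chosen so that
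\[ [W_0]_{\A_1}\le C(n,p)[W]_{\A_p}^{2p},\qquad[W_1]_{\A_\infty}\le C(n,p)[W]_{\A_p}^{2p'}. \]
\end{theorem}

For positive operators on a Hilbert space this reads $W=W_0^{1/p}W_1^{1/p'}$. In the next theorem $\F$ is a family of pairs $(f,g)$ of measurable $X$-valued functions, neither of which vanishes almost everywhere. An inequality for $\F$ is understood to hold for each pair for which its left-hand side is finite.

\begin{theorem}\label{thm:extrapolation}
Suppose that for some $1\le p_0\le\infty$, some increasing function $\Psi$, and every operator weight $V\in\A_{p_0}$,
\[ \|f\|_{L^{p_0}(V)}\le\Psi([V]_{\A_{p_0}})\|g\|_{L^{p_0}(V)},\qquad(f,g)\in\F. \]
Then for all $1<p<\infty$ and all $W\in\A_p$,
\[ \|f\|_{L^p(W)}\le4\Psi\big(C(n,p)[W]_{\A_p}^{\beta}\big)\|g\|_{L^p(W)},\qquad(f,g)\in\F, \]
where $\beta=\max\{p'+1,2p+2\}$.
\end{theorem}

\begin{remark}
For fixed $d$ the exponents in~\cite{BC} are smaller than those in Theorems~\ref{thm:factorization} and~\ref{thm:extrapolation}, and we do not claim that ours are optimal. Also, bounded mean oscillation is not necessary for the boundedness of $H$, as diagonal weights on $\ell^2$ show. By~\cite{GPTV2} it cannot simply be dropped. We do not characterize the operator weights outside $\BMO$ for which $H$ is bounded.
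\end{remark}

\begin{remark}
The case $p=2$, $T=H$, $X=\ell^2$ of Theorem~\ref{thm:Ap}, without the bound on the constant, can be deduced from~\cite{P}. Theorem~\ref{thm:bmo} applies to weights for which $|W|_{\op}$ is not even locally in $L^p$: see Remark~\ref{rem:example}. Its linear counterpart, for commutators whose symbols have bounded mean oscillation in the operator norm, was studied by Wei and Zhang~\cite{WZ}.
\end{remark}

To prove the upper bounds we use the stopping argument of Lerner and Ombrosi~\cite{LO}. As in~\cite{NPTV}, the norm on $X$ may be changed at each stopping cube. There are two new points. First, in place of the John ellipsoid we use either an average of the norms $|W(z)\cdot|$ or one of them at a typical point $z$. Singular integrals are uniformly bounded with respect to these norms. Second, under \eqref{eqn:av} we cannot control the averages of the norm of $f$, but only the norms of its averages. We therefore carry out the Calder\'on--Zygmund decomposition with the convex-set valued maximal operator of~\cite{BC}.

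The example in Theorem~\ref{thm:sharp} is explicit. It combines two scalar weights that concentrate on a Cantor set (such sets are also used in~\cite{BYY}) with a block triangular representation of $\R$. One entry of $WHW^{-1}$ is then essentially a fractional integral between the two scalar weights. Its kernel has constant sign, so no remodeling as in~\cite{DPTV} is required.

\medskip

The paper is organized as follows. In Section~\ref{section:weights} we gather the properties of the two $\A_p$ conditions. In Section~\ref{section:maximal} we prove an unweighted stopping lemma, and in Section~\ref{section:sio} we use it to prove Theorems~\ref{thm:bmo} and~\ref{thm:Ap}. Theorem~\ref{thm:sharp} is proved in Section~\ref{section:sharp}. Sections~\ref{section:factorization} and~\ref{section:extrapolation} are devoted to factorization and extrapolation.

Throughout, $1<p<\infty$ is fixed. The norms of $X$ and $X^*$, and Lebesgue measure, are denoted by $|\cdot|$. Given a cube $Q$, $\ell(Q)$ is its side length and $3Q$ is its concentric triple. We let $M$ be the uncentered Hardy--Littlewood maximal operator over cubes, and $M_rh=M(|h|^r)^{1/r}$. The constants $C$ and $c$ may change from line to line, but they never depend on the weight.

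\section{Operator weights and $\A_p$ conditions}
\label{section:weights}

Given an operator weight $W$, define the norm function $\rho_x(v)=|W(x)v|$ on $X$, and its dual $\rho_x^*(\xi)=|W^{-1}(x)^*\xi|$ on $X^*$. By separability these functions and $D$ are measurable. For all $x,\,y,\,z$,
\begin{equation}\label{eqn:D}
\rho_x\le D(x,y)\rho_y,\qquad\rho_y^*\le D(x,y)\rho_x^*,\qquad D(x,y)\le D(x,z)D(z,y).
\end{equation}
We write $\rho(f)$ for the function $x\mapsto\rho_x(f(x))$, and similarly $\rho^*(g)$. If $h$ is locally integrable, then
\begin{equation}\label{eqn:duality}
\|h\|_{L^p(W)}=\sup\bigg\{\bigg|\int\langle h,g\rangle\,dx\bigg|:g\in L^\infty_c(\R^n,X^*),\ \|\rho^*(g)\|_{p'}\le1\bigg\},
\end{equation}
and the same is true with the roles of $X$ and $X^*$ reversed. Indeed, on a bounded set where $|h|$, $|W|_{\op}$ and $|W^{-1}|_{\op}$ are bounded this is the usual duality, and such sets exhaust $\R^n$.

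We first record the scalar estimates that we will need.

\begin{lemma}\label{lemma:scalar}
Given $K\ge1$, there exist $1<r<p$ and $1<t<p'$ such that
\begin{equation}\label{eqn:Mr}
\|M_r\|_{L^p}\le C(n,p)K^{p'-1},\qquad\|M_t\|_{L^{p'}}\le C(n,p)K^{p-1},
\end{equation}
and such that the following holds. If $[w]_{\A_p}\le K$ and $[\sigma]_{\A_{p'}}\le K$, then for every cube $P$ and $h\ge0$,
\begin{equation}\label{eqn:RH}
\avgint_P\sigma h\le2\|\sigma\|_{p',P}\|h\|_{r,P},\qquad\avgint_Pwh\le2\|w\|_{p,P}\|h\|_{t,P}.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry it suffices to find $r$. The sharp reverse H\"older inequality~\cite[Theorem~2.3]{HP} states that if $u$ is in the classical class $A_q$ and $0<\varepsilon\le c(n)/[u]_{A_q}$, then $\|u\|_{1+\varepsilon,P}\le2\|u\|_{1,P}$. Apply it to $u=\sigma^{p'}$ with $\varepsilon=c(n)K^{-p'}\le1$, and define $r$ by $r'=p'(1+\varepsilon)$. Then \eqref{eqn:RH} follows from H\"older's inequality.

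Now let $q=p/r$. We have $1/q'\ge1/r-1/p\ge\varepsilon/(2p')$. The weak $(1,1)$ inequality for $M$ gives $\|M\|_{L^q}^q\le C(n)2^qq'$. Hence, $\|M_r\|_{L^p}^p\le C(n,p)K^{p'}$.
\end{proof}

\begin{lemma}\label{lemma:av}
Suppose that $[W]_{\Aav_p}\le K$, and let $v\in X$ and $\xi\in X^*$ be non-zero. Then $[\rho(v)]_{\A_p}\le K$ and $[\rho^*(\xi)]_{\A_{p'}}\le K$. Moreover, if $P$ is a cube and $E\subset P$ satisfies $|E|\ge|P|/2$, then
\[ \|\rho(v)\|_{p,P}\le2K\sup_{x\in E}\rho_x(v),\qquad\|\rho^*(\xi)\|_{p',P}\le2K\sup_{x\in E}\rho_x^*(\xi). \]
\end{lemma}

\begin{proof}
Apply \eqref{eqn:av} to $f=\varphi v$, where $\varphi$ is a scalar function. This shows that $A_P$ has norm at most $K$ with respect to the scalar weight $\rho(v)$, which is the $\A_p$ condition. The choice $\varphi=\chi_E$ gives the first inequality. By \eqref{eqn:duality} we also have $\|\rho^*(A_Pg)\|_{p'}\le K\|\rho^*(g)\|_{p'}$, so the same argument applies to $\rho^*(\xi)$.
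\end{proof}

The next lemma is our substitute for the reducing operators of the matrix theory. Recall that $s=\min\{p,p'\}$.

\begin{lemma}\label{lemma:reducing}
Suppose that $[W]_{\A_p}\le K$.
\begin{enumerate}[(a)]
\item We have $[W]_{\Aav_p}\le K$ and $\|W\|_{\BMO}\le\log(1+K)$.
\item If $w$ is a scalar weight such that $w(x)\le D(x,y)w(y)$ for all $x,\,y$, then $[w]_{\A_p}\le K$.
\item Given a cube $Q$, let $R_Q(v)=\|\rho(v)\|_{s,Q}$, and define
\[ a_Q(x)=\sup_{v\ne0}\frac{\rho_x(v)}{R_Q(v)},\qquad b_Q(y)=\sup_{v\ne0}\frac{R_Q(v)}{\rho_y(v)}. \]
Then $R_Q$ is an equivalent norm on $X$, $D(x,y)\le a_Q(x)b_Q(y)$, and the four quantities
\[ \|a_Q\|_{p,Q},\quad\|b_Q\|_{p',Q},\quad[a_Q]_{\A_p},\quad[b_Q]_{\A_{p'}} \]
are at most $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\rho_x(\avgint_Qf)\le\avgint_QD(x,y)\rho_y(f(y))\,dy$, the first part of (a) follows from H\"older's inequality. The second follows from Jensen's inequality. For (b), bound $D(x,y)$ below by $w(x)/w(y)$ in \eqref{eqn:Ap}.

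To prove (c), note that by \eqref{eqn:D} and the Cauchy--Schwarz inequality,
\[ \rho_x(v)\le\bigg(\avgint_QD(x,y)^{\frac12}\rho_y(v)^{\frac12}\,dy\bigg)^2\le R_Q(v)\avgint_QD(x,y)\,dy. \]
Hence, $\|a_Q\|_{p,Q}\le K$. Next, $b_Q(y)\le\|D(\cdot,y)\|_{s,Q}$. Since $s\le p'$ and $s\le p$, Minkowski's and H\"older's inequalities give
\[ \|b_Q\|_{p',Q}\le\bigg(\avgint_Q\|D(z,\cdot)\|_{p',Q}^s\,dz\bigg)^{\frac1s}\le K. \]
In particular $a_Q$ and $b_Q$ are finite at some points, so $R_Q$ is an equivalent norm. The bound on $D$ is immediate. Finally, by \eqref{eqn:D}, both $a_Q$ and $1/b_Q$ satisfy the hypothesis of (b).
\end{proof}

\begin{remark}\label{rem:example}
The class in Theorem~\ref{thm:bmo} is strictly larger than $\A_p$. Let $\{x_k\}$ be dense in the middle-thirds Cantor set $\mathcal C$, and let $W(x)=\diag(|x-x_k|^{-1/4})$ on $\ell^2$. The entries are uniformly in $\A_2$, so $W\in\Aav_2$. We have $D(x,y)^4\le1+|x-y|/\dist(x,\mathcal C)$. Also, for any interval $I$, the set of $x\in I$ with $\dist(x,\mathcal C)<\tau|I|$ has measure at most $C\tau^{1-\log_32}|I|$. Hence, $\|W\|_{\BMO}<\infty$. However, $|W(x)|_{\op}^2=\dist(x,\mathcal C)^{-1/2}$ is not locally integrable, so $W\notin\A_2$ by Lemma~\ref{lemma:reducing}(b).
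\end{remark}

\section{The convex-set valued maximal operator and a stopping lemma}
\label{section:maximal}

A \emph{Calder\'on--Zygmund operator} is a bounded operator $T$ on $L^2(\R^n)$ that is given, away from the support of $f$, by a kernel $k$ satisfying $|k(x,y)|\le C|x-y|^{-n}$ and, for some $\delta>0$,
\[ |k(x,y)-k(x',y)|+|k(y,x)-k(y,x')|\le\frac{C|x-x'|^\delta}{|x-y|^{n+\delta}},\qquad|x-y|\ge2|x-x'|. \]
We call $T$ \emph{smooth} if, in addition, $k$ is of class $C^n$ in $x$ off the diagonal and
\[ |\partial_x^\gamma k(x,y)|\le C|x-y|^{-n-|\gamma|},\qquad|\gamma|\le n. \]
By Figiel's theorem~\cite{F}, every Calder\'on--Zygmund operator is bounded on $L^q(\R^n,X)$, $1<q<\infty$, if $X$ is a UMD space.

In this section there are no weights. We fix a Banach space $(Y,\|\cdot\|)$ such that $T$ is bounded on $L^s(\R^n,Y)$. The constants depend only on $n$, $s$, the kernel, and the norm of $T$ on this space.

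For a locally integrable $Y$-valued function $f$, define
\[ M_Yf(x)=\sup\big\{M(\langle f,\xi\rangle)(x):\xi\in Y^*,\ \|\xi\|\le1\big\}. \]
When $Y=\R^d$, this is the norm of the convex-set valued maximal function~\cite[Section~5]{BC} of the segment joining $-f$ to $f$. The function $M_Yf$ is lower semicontinuous, and it can only decrease if $f$ is multiplied by a characteristic function. Almost everywhere we have $\|f\|\le M_Yf\le M(\|f\|)$. Finally, for any cube $P$ and bounded scalar function $\varphi$,
\begin{equation}\label{eqn:basic}
\bigg\|\int_P\varphi f\,dy\bigg\|\le\|\varphi\|_\infty|P|\,M_Yf(x),\qquad x\in P.
\end{equation}
In infinite dimensions $M_Yf$ can be much smaller than $M(\|f\|)$. Nevertheless, it controls $Tf$.

\begin{lemma}\label{lemma:weak}
Let $P$ be a cube and let $f\in L^\infty(\R^n,Y)$ be supported in $3P$. Then for $\lambda>0$ and $\tau\ge1$,
\[ \big|\{x\in P:M_Yf(x)\le\lambda,\ \|Tf(x)\|>\tau\lambda\}\big|\le C\tau^{-1}|P|. \]
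\end{lemma}

\begin{proof}
We may assume that $M_Yf\le\lambda$ at some point of $P$. Then $\avgint_{3P}|\langle f,\xi\rangle|\le\lambda$ whenever $\|\xi\|\le1$. A cube that meets both $3P$ and the complement of $9P$ is at least as large as $3P$. Hence, the open set $\Omega=\{M_Yf>\lambda\}$ is contained in $9P$.

Let $\{Q_i\}$ be a Whitney decomposition of $\Omega$, so that $\diam Q_i\le\dist(Q_i,\Omega^c)\le4\diam Q_i$. A fixed dilate of $Q_i$ meets $\Omega^c$, so by \eqref{eqn:basic},
\begin{equation}\label{eqn:whitney}
\bigg\|\int_{Q_i}\varphi f\,dy\bigg\|\le C\lambda\|\varphi\|_\infty|Q_i|.
\end{equation}
Let $f_i=(f-\avgint_{Q_i}f)\chi_{Q_i}$ and $f_0=f-\sum_{i\ge1}f_i$. Then $f_0$ is supported in $9P$ and $\|f_0\|_\infty\le C\lambda$. By the $L^s$ bound for $T$,
\[ |\{\|Tf_0\|>\tau\lambda/2\}|\le C\tau^{-s}|P|. \]
Let $c_i$ be the center of $Q_i$. If $x\notin\Omega$, then by the kernel estimate and \eqref{eqn:whitney},
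\[ \|Tf_i(x)\|=\bigg\|\int_{Q_i}\big(k(x,y)-k(x,c_i)\big)f_i(y)\,dy\bigg\|\le C\lambda|Q_i|\frac{\ell(Q_i)^\delta}{|x-c_i|^{n+\delta}}. \]
Therefore, $\int_{\Omega^c}\sum_{i\ge1}\|Tf_i\|\,dx\le C\lambda|\Omega|\le C\lambda|P|$. Since $\sum_{i\ge1}f_i$ converges in $L^s(\R^n,Y)$, Chebyshev's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lemma:stopping}
Let $Q$ be a cube, let $f\in L^\infty(\R^n,Y)$ be supported in $3Q$, and let $\lambda>0$. Suppose that $E\subset Q$, $|E|\le2^{-n-3}|Q|$, and $M_Yf\le\lambda$ on $Q\setminus E$. Then there exist disjoint dyadic subcubes $P_j$ of $Q$ with the following properties.
\begin{enumerate}[(a)]
\item $\sum_j|P_j|\le|Q|/2$, the cubes $P_j$ cover almost all of $E$, and none of them is contained in $E$.
\item The function $\Phi=(Tf)\chi_Q-\sum_jT(f\chi_{3P_j})\chi_{P_j}$ satisfies $\|\Phi\|\le C\lambda$ almost everywhere.
\item If $T$ is smooth, then for every $j$ and every $g\in L^\infty(\R^n,Y^*)$,
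\[ \bigg|\int_{P_j}\langle\Phi,g\rangle\,dx\bigg|\le C\lambda\sup_{\|v\|\le1}\int_{P_j}|\langle v,g\rangle|\,dx. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\tau$ so that $C\tau^{-1}\le2^{-n-3}$ in Lemma~\ref{lemma:weak}. Then the set
\[ E'=E\cup\{x\in Q:\|Tf(x)\|>\tau\lambda\} \]
has measure at most $2^{-n-2}|Q|$. Let $P_j$ be the maximal dyadic subcubes of $Q$ with $|P_j\cap E'|>2^{-n-1}|P_j|$. They cover almost all of $E'$, and $\sum_j|P_j|\le|Q|/2$. By maximality, $|P_j\cap E'|\le|P_j|/2$. This proves (a), and also (b) outside the cubes $P_j$.

On $P_j$ we have $\Phi=T(f\chi_{(3P_j)^c})$, and this is given by the kernel. Apply Lemma~\ref{lemma:weak} to $P_j$ and $f\chi_{3P_j}$. It shows that $\|T(f\chi_{3P_j})\|\le\tau\lambda$ on a subset of $P_j\setminus E'$ of positive measure. Hence, there exists $x_j\in P_j$ such that
\[ M_Yf(x_j)\le\lambda,\qquad\|\Phi(x_j)\|\le2\tau\lambda. \]
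For $x\in P_j$, $m\ge1$ and $y\in3^{m+1}P_j\setminus3^mP_j$, the size and smoothness conditions on the kernel give
\[ |k(x,y)-k(x_j,y)|\le C3^{-m\delta}|3^{m+1}P_j|^{-1}. \]
If we apply \eqref{eqn:basic} on each of these annuli and sum over $m$, we get $\|\Phi(x)-\Phi(x_j)\|\le C\lambda$. This proves (b).

Now suppose that $T$ is smooth. Given $A\subset\{1,\ldots,n\}$, let $\partial_A=\prod_{i\in A}\partial_i$. If $A\ne\emptyset$, the same decomposition into annuli gives
\[ \|\partial_A\Phi\|\le C\lambda\,\ell(P_j)^{-|A|}\quad\text{on }P_j. \]
By (b), this also holds for $A=\emptyset$. Let $z$ be the corner of $P_j$ with the smallest coordinates. The fundamental theorem of calculus, applied in each variable, gives
\[ \Phi(x)=\sum_A\int_{\prod_{i\in A}[z_i,x_i]}\partial_A\Phi(u_A,z_{A^c})\,du_A,\qquad x\in P_j. \]
Pair this with $g(x)$, and integrate first in $x$. For fixed $u_A$ the vector $\partial_A\Phi(u_A,z_{A^c})$ does not depend on $x$, and $u_A$ ranges over a set of measure $\ell(P_j)^{|A|}$. This proves (c).
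\end{proof}

\section{Weighted norm inequalities for singular integrals}
\label{section:sio}

In this section $X$ is a separable UMD space. Let $K=[W]_{\Aav_p}$ in the proof of Theorem~\ref{thm:bmo}, and $K=[W]_{\A_p}$ in the proof of Theorem~\ref{thm:Ap}. In either case $K\ge1$; let $r$ and $t$ be given by Lemma~\ref{lemma:scalar}. Fix $f\in L^\infty_c(\R^n,X)$ and $g\in L^\infty_c(\R^n,X^*)$ such that
\[ F=\rho(f)\in L^p,\qquad G=\rho^*(g)\in L^{p'}. \]
By \eqref{eqn:duality}, it will suffice to estimate $\int\langle Tf,g\rangle$. We first reduce this to an estimate on a single cube.

\begin{prop}\label{prop:iteration}
Suppose that every cube $Q$ has disjoint dyadic subcubes $P_j$, with $\sum_j|P_j|\le|Q|/2$, such that the function
\[ \Phi_Q=T(f\chi_{3Q})\chi_Q-\sum_jT(f\chi_{3P_j})\chi_{P_j} \]
satisfies
\begin{equation}\label{eqn:one-cube}
\bigg|\int_Q\langle\Phi_Q,g\rangle\,dx\bigg|\le A|Q|\,\|F\|_{r,3Q}\|G\|_{t,3Q}.
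\end{equation}
Then
\[ \bigg|\int\langle Tf,g\rangle\,dx\bigg|\le C(n,p)AK^{pp'-2}\|F\|_p\|G\|_{p'}. \]
\end{prop}

\begin{proof}
Let $\Ss_0$ consist of a single cube $Q_0$ that contains the supports of $f$ and $g$. Let $\Ss_{m+1}$ consist of the cubes $P_j$ associated with the cubes in $\Ss_m$. By induction,
\[ \int\langle Tf,g\rangle=\sum_{i<m}\sum_{Q\in\Ss_i}\int_Q\langle\Phi_Q,g\rangle+\sum_{Q\in\Ss_m}\int_Q\langle T(f\chi_{3Q}),g\rangle. \]
Since $T$ is bounded on $L^2(\R^n,X)$, the last sum is at most $C\|f\|_\infty\|g\|_\infty2^{-m}|Q_0|$, and so tends to $0$.

For $Q\in\Ss=\bigcup_m\Ss_m$, let $Q^\flat=Q\setminus\bigcup_jP_j$. These sets are disjoint and $|Q^\flat|\ge|Q|/2$. Hence, by \eqref{eqn:one-cube},
\[ \bigg|\int\langle Tf,g\rangle\bigg|\le2A\sum_{Q\in\Ss}\int_{Q^\flat}M_rF\,M_tG\le2A\|M_rF\|_p\|M_tG\|_{p'}. \]
The conclusion follows from \eqref{eqn:Mr}, since $p+p'=pp'$.
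\end{proof}

If $f=0$ on $3Q$, then \eqref{eqn:one-cube} holds with no cubes $P_j$. We will therefore assume below that this is not the case.

\begin{proof}[Proof of Theorem~\ref{thm:Ap}]
Fix a cube $Q$. Let $R$, $a$, $b$ be given by Lemma~\ref{lemma:reducing} for the cube $3Q$, and let $Y=(X,R)$. By Fubini's theorem,
\[ \int R(Th)^s\,dx=\avgint_{3Q}\int|T(W(z)h)(x)|^s\,dx\,dz\le\|T\|_{L^s(\R^n,X)}^s\int R(h)^s\,dx. \]
Thus the results of Section~\ref{section:maximal} hold for $Y$, with constants independent of $Q$ and $W$.

We have $M_Y(f\chi_{3Q})\le M(bF\chi_{3Q})$. By the weak $(1,1)$ inequality, Lemma~\ref{lemma:stopping} applies to $f\chi_{3Q}$ with $\lambda=C(n)\avgint_{3Q}bF$. Part (b) of that lemma gives $\rho(\Phi_Q)\le C\lambda a$. Hence, by \eqref{eqn:RH} and Lemma~\ref{lemma:reducing}(c),
\[ \bigg|\int_Q\langle\Phi_Q,g\rangle\bigg|\le C|Q|\avgint_{3Q}bF\avgint_{3Q}aG\le CK^2|Q|\,\|F\|_{r,3Q}\|G\|_{t,3Q}. \]
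Proposition~\ref{prop:iteration}, with $A=CK^2$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bmo}]
Fix a cube $Q$, and choose $z\in3Q$ such that
\[ \avgint_{3Q}\big(\log^+D(x,z)+\log^+D(z,x)\big)\,dx\le2\|W\|_{\BMO}. \]
Let $Y=(X,\rho_z)$. This space is isometric to $X$, and its dual norm is $\rho_z^*$. For a constant $\gamma\ge1$ to be chosen, let $\Lambda=e^{\gamma\|W\|_{\BMO}}$ and
\[ Z=\{x\in3Q:\max\{D(x,z),D(z,x)\}>\Lambda\}. \]
Then $|Z|\le2\gamma^{-1}|3Q|$. By \eqref{eqn:D}, on $3Q\setminus Z$ we have $\rho_x\le\Lambda\rho_z$ and $\rho_x^*\le\Lambda\rho_z^*$.

Let $E$ be the set of points in $Q$ where at least one of the inequalities
\[ M\chi_Z\le\tfrac12,\qquad M_r(F\chi_{3Q})\le\gamma\|F\|_{r,3Q},\qquad M_t(G\chi_{3Q})\le\gamma\|G\|_{t,3Q} \]
fails. By the weak $(1,1)$ inequality, we can fix $\gamma=\gamma(n)$ so that $|E|\le2^{-n-3}|Q|$.

Suppose that a cube $P\subset3Q$ meets $Q\setminus E$. Then $|P\setminus Z|\ge|P|/2$. If $\rho_z^*(\xi)\le1$, Lemma~\ref{lemma:av} shows that $\|\rho^*(\xi)\|_{p',P}\le2K\Lambda$ and that \eqref{eqn:RH} applies to $\rho^*(\xi)$. Therefore,
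\begin{equation}\label{eqn:f-weak}
\avgint_P|\langle f,\xi\rangle|\le\avgint_P\rho^*(\xi)F\le4K\Lambda\|F\|_{r,P}\le\lambda:=4\gamma K\Lambda\|F\|_{r,3Q}.
\end{equation}
In the same way, if $\rho_z(v)\le1$, then
\begin{equation}\label{eqn:g-weak}
\avgint_P|\langle v,g\rangle|\le\lambda':=4\gamma K\Lambda\|G\|_{t,3Q}.
\end{equation}

If a cube meets $3Q$, its intersection with $3Q$ lies in a subcube of $3Q$ that is no larger. So \eqref{eqn:f-weak} shows that $M_Y(f\chi_{3Q})\le\lambda$ on $Q\setminus E$, and we can apply Lemma~\ref{lemma:stopping}. Each $P_j$ meets $Q\setminus E$. Hence, by part (c) of that lemma and \eqref{eqn:g-weak},
\[ \sum_j\bigg|\int_{P_j}\langle\Phi_Q,g\rangle\bigg|\le C\lambda\lambda'|Q|. \]
Almost every other point of $Q$ lies outside $E$, and so outside $Z$. At such points, part (b) gives $|\langle\Phi_Q,g\rangle|\le C\lambda\Lambda G$. Since $\int_QG\le3^n|Q|\,\|G\|_{t,3Q}$, we conclude that \eqref{eqn:one-cube} holds with $A=CK^2\Lambda^2$. The upper bound now follows from Proposition~\ref{prop:iteration}.

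Finally, let $n=1$. If $f$ is supported in an interval $I$ with center $x_I$, then for almost every $x$,
\[ (x-x_I)Hf(x)-H\big((\cdot-x_I)f\big)(x)=\frac1\pi\int_If(y)\,dy. \]
Since $|x-x_I|\le|I|/2$ on $I$, this gives $\|A_I\|_{L^p(W)}\le\pi\|H\|_{L^p(W)}$.
\end{proof}

\section{Sharpness of the exponent}
\label{section:sharp}

In this section we prove Theorem~\ref{thm:sharp}. All constants depend only on $p$. Fix an integer $N\ge4$, and let
\[ B=2^N,\qquad\delta_1=\frac{N^{-p}}p,\qquad\delta_2=\frac{N^{-p'}}{p'},\qquad
h_1=\frac1N\Big(\frac1p-\delta_1\Big),\qquad h_2=\frac1N\Big(\frac1{p'}-\delta_2\Big). \]
Put $\alpha=h_1+h_2$. Then $N\alpha=1-\delta_1-\delta_2$, and $h_1$, $h_2$, $\alpha$ are all comparable to $1/N$. Fix an even integer $J\ge2/\min\{\delta_1,\delta_2\}$.

\subsection*{The scalar weights}
For $i\ge1$, let $S_i$ be the set of $x\in\R$ such that the fractional part of $B^ix$ lies in $[\frac14,\frac34)$. Define $\Omega_0=\R$ and $\Omega_j=S_1\cap\dots\cap S_j$. Let
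\[ L(x)=\max\{j\le J:x\in\Omega_j\},\qquad w_1=B^{h_1L},\qquad w_2=B^{h_2L}. \]
The set $\Omega_j$ is a union of dyadic intervals of length $B^{-j}/4$. The set $S_i$ occupies half of each dyadic interval of length at least $B^{-i}$. By induction, if $I$ is dyadic and $|I|\ge B^{-j-1}$, then
\begin{equation}\label{eqn:density}
|I\cap S_{j+1}\cap\dots\cap S_m|=2^{j-m}|I|,\qquad m\ge j.
\end{equation}

\begin{lemma}\label{lemma:cantor}
Given any interval $I$, there exists an integer $k\ge0$ such that $L\ge k$ on $I$, $\min\{|I|,1\}\le B^{-k}$, and
\begin{equation}\label{eqn:tail}
|\{x\in I:L(x)\ge m\}|\le8\cdot2^{k-m}|I|,\qquad m\ge k.
\end{equation}
\end{lemma}

\begin{proof}
Let $j\ge0$ be the smallest integer with $|I|>B^{-j-1}$, and let $k=\min\{j,\min_IL\}$. The first two properties are clear. Since \eqref{eqn:tail} is trivial if $m\le k+1$ or $m>J$, we assume that $k+2\le m\le J$.

Suppose first that $j\le k+2$. The set $S_{j+1}\cap\dots\cap S_m$ has period $B^{-j-1}<|I|$. By \eqref{eqn:density}, it meets $I$ in a set of measure at most $2\cdot2^{j-m}|I|$. This gives \eqref{eqn:tail}.

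Now suppose that $j\ge k+3$. Then $I$ meets the complement of $\Omega_{k+1}$, and $|I|\le B^{-k-3}$. The boundary points of $\Omega_{k+1}$ are integer multiples of $B^{-k-2}$, and so are at distance at least $B^{-k-2}/4$ from $S_{k+2}$. Hence, $I$ does not meet $\Omega_{k+2}$, and the set in \eqref{eqn:tail} is empty.
\end{proof}

\subsection*{The matrix weight}
Let $\nu$ be a large integer, to be chosen at the end, and let $d=2\nu+2$. Write $\R^d=\R\oplus\C^\nu\oplus\R$, where $\C^\nu$ is regarded as a real Euclidean space. For $\theta\in\R$, let $U_\theta$ be the rotation $(z_m)\mapsto(e^{im\theta}z_m)$ of $\C^\nu$. Define the vectors
\[ \xi=\big(i\sqrt\alpha\,m^{-\frac12-h_1}\big)_{m=1}^\nu,\qquad\zeta=\big(\sqrt\alpha\,m^{-\frac12-h_2}\big)_{m=1}^\nu. \]
Their real inner products are
\[ \kappa(\theta):=\xi^tU_\theta\zeta=\alpha\sum_{m=1}^\nu\frac{\sin m\theta}{m^{1+\alpha}}. \]
In particular, $\xi^t\zeta=0$.

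\begin{lemma}\label{lemma:helix}
Let $\varepsilon=\min\{|\theta|,1\}$. Then, uniformly in $\nu$ and $N$,
\[ |\xi^t(U_\theta-I)|\le C\varepsilon^{h_1},\qquad|(U_\theta-I)\zeta|\le C\varepsilon^{h_2},\qquad|\kappa(\theta)|\le C\alpha\varepsilon^\alpha. \]
\end{lemma}

\begin{proof}
For $h=h_1$ or $h_2$, if we split the sum at $m=1/\varepsilon$ we get
\[ \alpha\sum_mm^{-1-2h}|e^{im\theta}-1|^2\le4\alpha\sum_mm^{-1-2h}\min\{m\varepsilon,1\}^2\le C\frac\alpha h\varepsilon^{2h}. \]
This gives the first two estimates. For the third, by periodicity we may assume that $0<|\theta|\le\pi$. The terms with $m\le1/|\theta|$ contribute at most $\alpha|\theta|\sum_{m\le1/|\theta|}m^{-\alpha}\le C\alpha|\theta|^\alpha$. Sums of consecutive values of $\sin m\theta$ are bounded by $\pi/|\theta|$, so by summation by parts the remaining terms satisfy the same bound.
\end{proof}

Now define
\[ \Pi(\theta)=
\begin{pmatrix}1&\xi^t&0\\0&I&\zeta\\0&0&1\end{pmatrix}
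\begin{pmatrix}1&0&0\\0&U_\theta&0\\0&0&1\end{pmatrix}
\begin{pmatrix}1&\xi^t&0\\0&I&\zeta\\0&0&1\end{pmatrix}^{-1}
=\begin{pmatrix}1&\xi^t(U_\theta-I)&-\kappa(\theta)\\0&U_\theta&(I-U_\theta)\zeta\\0&0&1\end{pmatrix}, \]
and let
\[ W(x)=\diag\big(w_1(x),I,w_2(x)^{-1}\big)\,\Pi(x). \]
(To get a positive definite weight, replace $W$ by $(W^tW)^{1/2}$; this changes neither $\rho$ nor $D$.) Since $\Pi(x)\Pi(y)^{-1}=\Pi(x-y)$, with $\theta=x-y$ we have
\begin{equation}\label{eqn:kernel}
W(x)W^{-1}(y)=
\begin{pmatrix}
w_1(x)/w_1(y)&w_1(x)\xi^t(U_\theta-I)&-w_1(x)\kappa(\theta)w_2(y)\\
0&U_\theta&w_2(y)(I-U_\theta)\zeta\\
0&0&w_2(y)/w_2(x)
\end{pmatrix}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We first estimate the characteristics. Fix an interval $I$, let $k$ be given by Lemma~\ref{lemma:cantor}, and let $\bar w_i=B^{-h_ik}w_i$. Then $\bar w_i\ge1$ on $I$. For $x,\,y\in I$ we have $\min\{|x-y|,1\}\le B^{-k}$. So by \eqref{eqn:kernel} and Lemma~\ref{lemma:helix},
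\begin{equation}\label{eqn:D-example}
D(x,y)\le C\big(\bar w_1(x)+\bar w_2(y)+\alpha\bar w_1(x)\bar w_2(y)\big).
\end{equation}
Since $\bar w_1^p=2^{(1-N^{-p})(L-k)}$, it follows from \eqref{eqn:tail} that
\[ \avgint_I\bar w_1^p\le8\sum_{m\ge0}2^{-mN^{-p}}\le CN^p. \]
In the same way, $\|\bar w_2\|_{p',I}\le CN$. Therefore,
\[ [W]_{\A_p}\le C(N+\alpha N^2)\le CN. \]
Again by \eqref{eqn:D-example}, $\log^+D(x,y)\le C+(L(x)-k)+(L(y)-k)$. By \eqref{eqn:tail} this gives $\|W\|_{\BMO}\le C$. The inequality $[W]_{\Aav_p}\le[W]_{\A_p}$ is Lemma~\ref{lemma:reducing}(a).

\medskip

We now bound $\|H\|_{L^p(W)}$ from below. Let $\varphi=2^{L/p}\chi_{[0,1)}$ and $\psi=2^{L/p'}\chi_{[0,1)}$. By \eqref{eqn:density},
\[ \|\varphi\|_p\|\psi\|_{p'}=\int_0^12^L\,dx\le J+1. \]
Let $f=\varphi W^{-1}e_d$, where $e_d$ is the last basis vector; then $\|f\|_{L^p(W)}=\|\varphi\|_p$. Pair the first coordinate of $WHf$ with $\psi$. By \eqref{eqn:kernel}, we get
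\begin{equation}\label{eqn:lower}
\pi(J+1)\|H\|_{L^p(W)}\ge\int_0^1\int_0^1\frac{\kappa(x-y)}{x-y}\,2^{(1-\delta_1)L(x)}\,2^{(1-\delta_2)L(y)}\,dx\,dy.
\end{equation}
By Lemma~\ref{lemma:helix} and dominated convergence, as $\nu\to\infty$ the right-hand side tends to the same integral with $\kappa$ replaced by
\[ \kappa_\infty(\theta)=\alpha\sum_{m=1}^\infty\frac{\sin m\theta}{m^{1+\alpha}}
=\frac\alpha{2\Gamma(1+\alpha)}\int_0^\infty\frac{u^\alpha\sin\theta}{\cosh u-\cos\theta}\,du. \]
Call this limit $\mathcal I$. The second formula comes from writing $m^{-1-\alpha}=\Gamma(1+\alpha)^{-1}\int_0^\infty u^\alpha e^{-mu}\,du$ and summing the geometric series.

If $0<\theta\le1$, the integrand is positive, and the range $\theta/2<u<\theta$ gives $\kappa_\infty(\theta)\ge c\alpha\theta^\alpha$. Since $\kappa_\infty$ is odd, for distinct $x,\,y\in[0,1)$ we get
\[ \frac{\kappa_\infty(x-y)}{x-y}\ge c\alpha|x-y|^{\alpha-1}\ge c\alpha\sum_I|I|^{\alpha-1}\chi_I(x)\chi_I(y), \]
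where the sum is over the dyadic subintervals of $[0,1)$. Hence,
\begin{equation}\label{eqn:dyadic}
\mathcal I\ge c\alpha\sum_I|I|^{1+\alpha}\avgint_I2^{(1-\delta_1)L}\avgint_I2^{(1-\delta_2)L}.
\end{equation}

Fix $0\le j<J/2$, and consider the dyadic intervals $I\subset\Omega_j\cap[0,1)$ with $B^{-j-1}\le|I|\le B^{-j}/4$. There are $N-1$ possible lengths, and the intervals of each length have total measure $2^{-j}$. For each such $I$,
\[ |I|^\alpha\ge B^{-(j+1)\alpha}\ge\tfrac12\,2^{-j(1-\delta_1-\delta_2)}. \]
By \eqref{eqn:density}, the set $\{L=m\}$ has relative measure $2^{j-m-1}$ in $I$ when $j\le m<J$. Since $J-j>1/\delta_i$,
\[ \avgint_I2^{(1-\delta_i)L}\ge\tfrac12\,2^{j(1-\delta_i)}\sum_{m=j}^{J-1}2^{-\delta_i(m-j)}\ge\frac{2^{j(1-\delta_i)}}{4\delta_i},\qquad i=1,2. \]
When we multiply these estimates, the powers of $2^j$ cancel. Thus each $j$ contributes at least $c\alpha(N-1)/(\delta_1\delta_2)\ge cN^{p+p'}$ to \eqref{eqn:dyadic}. Different values of $j$ use different lengths, so $\mathcal I\ge cJN^{pp'}$. If $\nu$ is large enough, \eqref{eqn:lower} now gives $\|H\|_{L^p(W)}\ge cN^{pp'}$.
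\end{proof}

\section{Factorization of operator weights}
\label{section:factorization}

In this section and the next we do not need the UMD property. Bownik and Cruz-Uribe observed that the factors of $W$ can be taken to be scalar multiples of $W$. This allows us to work entirely with scalar functions. For $h\ge0$, define
\[ \M h(x)=\sup_{Q\ni x}\avgint_QD(x,y)h(y)\,dy,\qquad\M'h(y)=\sup_{Q\ni y}\avgint_QD(x,y)h(x)\,dx. \]
If $\omega$ is a positive function, then $D_{\omega W}(x,y)=D(x,y)\omega(x)/\omega(y)$. Hence,
\begin{equation}\label{eqn:endpoint}
\M\omega\le C\omega\ \Longrightarrow\ [\omega^{-1}W]_{\A_\infty}\le C,\qquad
\M'\omega\le C\omega\ \Longrightarrow\ [\omega W]_{\A_1}\le C.
\end{equation}

\begin{prop}\label{prop:maximal}
If $K=[W]_{\A_p}<\infty$, then
\[ \|\M\|_{L^p}\le C(n,p)K^{p'+1},\qquad\|\M'\|_{L^{p'}}\le C(n,p)K^{p+1}. \]
\end{prop}

\begin{proof}
We prove the first estimate; for the second, exchange the roles of $a_Q$ and $b_Q$. Every cube lies in a cube of comparable size from one of $3^n$ dyadic grids (see~\cite[Section~5]{BC}). So it suffices to fix one grid, and by monotone convergence we may consider only its cubes of side length at most $2^m$.

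Fix $h\in L^p$, $h\ge0$. We build a family $\Ss$ of cubes, starting with all the cubes of side length $2^m$. Given $Q\in\Ss$, add to $\Ss$ the maximal dyadic cubes $P\subset Q$ such that $\avgint_Pb_Qh>2\avgint_Qb_Qh$. They cover at most half of $Q$.

Given a dyadic cube $P$, let $Q$ be the smallest cube in $\Ss$ that contains it. By Lemma~\ref{lemma:reducing}(c) and \eqref{eqn:RH}, for $x\in P$,
\[ \avgint_PD(x,y)h(y)\,dy\le2a_Q(x)\avgint_Qb_Qh\le4Ka_Q(x)\|h\|_{r,Q}. \]
Therefore, the $p$-th power of the norm of the dyadic maximal function is at most
\[ (4K)^p\sum_{Q\in\Ss}\|h\|_{r,Q}^p\int_Qa_Q^p\le(4K^2)^p\sum_{Q\in\Ss}|Q|\,\|h\|_{r,Q}^p\le2(4K^2)^p\|M_rh\|_p^p. \]
The conclusion follows from \eqref{eqn:Mr}.
\end{proof}

\begin{remark}
For a matrix weight and a convex-set valued function $F$, the maximal operator of~\cite{BC} satisfies $|W(x)MF(x)|\le\M(|WF|)(x)$. By Proposition~\ref{prop:maximal}, it is bounded with a constant independent of $d$.
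\end{remark}

For reverse factorization we introduce, for $1\le q\le\infty$,
\[ \{W\}_q=\sup_Q\big\|x\mapsto\|D_W(x,\cdot)\|_{q',Q}\big\|_{q,Q}. \]
If $q>1$, this is equal to $[W]_{\A_q}$.

\begin{lemma}\label{lemma:reverse}
Let $W$ be an operator weight.
\begin{enumerate}[(a)]
\item We have $\{W\}_1\le[W]_{\A_1}^2$.
\item If $u_0,\,u_1$ are positive scalar functions, $0\le\theta\le1$, and $\frac1q=\frac{1-\theta}{q_0}+\frac\theta{q_1}$, then
\[ \{u_0^{1-\theta}u_1^\theta W\}_q\le\{u_0W\}_{q_0}^{1-\theta}\{u_1W\}_{q_1}^\theta. \]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eqn:D} and the Cauchy--Schwarz inequality, for almost every $y\in Q$ and all $x$,
\[ D(x,y)\le\avgint_QD(x,z)\,dz\avgint_QD(z,y)\,dz\le[W]_{\A_1}\avgint_QD(x,z)\,dz. \]
Take the essential supremum in $y$ and average in $x$ to get (a). For (b), the function $D$ associated with $u_0^{1-\theta}u_1^\theta W$ equals $D_{u_0W}^{1-\theta}D_{u_1W}^\theta$. Apply H\"older's inequality, first in $y$ and then in $x$.
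\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factorization}]
If $u_0$ and $u_1$ exist, then Lemma~\ref{lemma:reverse}, with $q_0=1$, $q_1=\infty$ and $\theta=1/p'$, gives the bound on $[W]_{\A_p}$.

Conversely, let $K=[W]_{\A_p}<\infty$. We use the iteration argument of Coifman, Jones and Rubio de Francia~\cite{CJR}. For $h\ge0$, let
\[ Sh=\big(\M(h^{p'})\big)^{1/p'}+\big(\M'(h^p)\big)^{1/p}. \]
This operator is countably subadditive. By Proposition~\ref{prop:maximal} it is bounded on $L^{pp'}$, with norm at most $A=C(n,p)K^2$. Fix a strictly positive $h\in L^{pp'}$, and let
\[ \phi=\sum_{k=0}^\infty(2A)^{-k}S^kh. \]
Then $0<\phi<\infty$ almost everywhere, and $S\phi\le2A\phi$. Hence, $\M'(\phi^p)\le(2A)^p\phi^p$ and $\M(\phi^{p'})\le(2A)^{p'}\phi^{p'}$. By \eqref{eqn:endpoint}, we may take $u_0=\phi^p$ and $u_1=\phi^{-p'}$.
\end{proof}

\section{Extrapolation of operator weights}
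\label{section:extrapolation}

With Proposition~\ref{prop:maximal} and Lemma~\ref{lemma:reverse} in hand, we can follow the scalar argument in~\cite[Chapter~3]{CMP}, as was done for matrix weights in~\cite{BC}.

\begin{proof}[Proof of Theorem~\ref{thm:extrapolation}]
Let $K=[W]_{\A_p}$, fix $(f,g)\in\F$, and put $F=\rho(f)$ and $G=\rho(g)$. We may assume that $\|F\|_p$ and $\|G\|_p$ are finite, and that $p\ne p_0$. There are two cases.

\subsection*{Case I: $p<p_0\le\infty$}
Let $\theta=p/p_0$ and $h=F/\|F\|_p+G/\|G\|_p$. Define
\[ \omega=\sum_{k=0}^\infty\big(2\|\M\|_{L^p}\big)^{-k}\M^kh. \]
Then $\omega$ is positive, $\omega\ge h$, $\|\omega\|_p\le4$, and $\M\omega\le CK^{p'+1}\omega$. Let $V=\omega^{\theta-1}W$. By \eqref{eqn:endpoint} and Lemma~\ref{lemma:reverse},
\[ [V]_{\A_{p_0}}\le[\omega^{-1}W]_{\A_\infty}^{1-\theta}[W]_{\A_p}^\theta\le CK^{p'+1}. \]
Since $\omega\ge G/\|G\|_p$, we have $\omega^{\theta-1}G\le\|G\|_p^{1-\theta}G^\theta$, and so $\|g\|_{L^{p_0}(V)}\le\|G\|_p$. In the same way, $\|f\|_{L^{p_0}(V)}\le\|F\|_p<\infty$. Therefore, by H\"older's inequality and our hypothesis,
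\[ \|F\|_p\le\|\omega\|_p^{1-\theta}\|f\|_{L^{p_0}(V)}\le4\Psi(CK^{p'+1})\|G\|_p. \]

\subsection*{Case II: $1\le p_0<p$}
Let $\theta=p'/p_0'$. Choose $h\ge0$ with $\|h\|_{p'}=1$ and $\int Fh=\|F\|_p$, and define
\[ \omega=\sum_{k=0}^\infty\big(2\|\M'\|_{L^{p'}}\big)^{-k}(\M')^kh. \]
Then $\omega$ is positive, $\omega\ge h$, $\|\omega\|_{p'}\le2$, and by \eqref{eqn:endpoint}, $[\omega W]_{\A_1}\le CK^{p+1}$. Let $V=\omega^{1-\theta}W$. If $p_0=1$, then $V=\omega W$. Otherwise, by Lemma~\ref{lemma:reverse},
\[ [V]_{\A_{p_0}}\le[\omega W]_{\A_1}^{2(1-\theta)}[W]_{\A_p}^\theta. \]
In either case, $[V]_{\A_{p_0}}\le CK^{2p+2}$. By H\"older's inequality,
\[ \|g\|_{L^{p_0}(V)}\le\|\omega\|_{p'}^{1-\theta}\|G\|_p\le2\|G\|_p, \]
and likewise $\|f\|_{L^{p_0}(V)}<\infty$. Hence,
\[ \|F\|_p\le\int F\omega^{1-\theta}h^\theta\,dx\le\|f\|_{L^{p_0}(V)}\le2\Psi(CK^{2p+2})\|G\|_p. \qedhere \]
\end{proof}

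\end{document}
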